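# Counting simple closed geodesics in windows of fixed length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mirzakhani proved that the number of simple closed geodesics of a given type and of length at most $L$ on a hyperbolic surface is asymptotic to $CL^d$, where $d=6g-6+2n$. We show that this formula can be differentiated when $d\ge 12$, in particular on every closed surface of genus at least three. For every hyperbolic structure and every fixed $h>0$, the number of such geodesics with length in $(L,L+h]$ is asymptotic to $hdCL^{d-1}$. Thus thickened horospheres equidistribute at every point of moduli space.

**Contents.** 1. Introduction. 2. Background material. 3. Linearization of hyperbolic length. 4. Equidistribution of thin slabs. 5. Equidistribution of thin shells.

## 1. Introduction

A closed hyperbolic surface has about $e^L/L$ oriented primitive closed geodesics of length at most $L$ [Hub59]. Since this growth is exponential, the formula also counts the geodesics with length in a window $(L,L+h]$ of any fixed size.

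Simple closed geodesics behave differently. Mirzakhani [Mir08b] proved that those of a given type grow polynomially. A fixed window then holds a proportion of order $1/L$ of them, and her theorem says nothing about it. The error term of Eskin, Mirzakhani and Mohammadi [EMM22] reaches windows of size $L^{1-\kappa}$ for a small $\kappa>0$. We know of no published result for shorter windows. For word length on the once-punctured torus there are exact formulas [BFL26]. Word length is an integer, however, so it cannot be evenly spread over short windows. A positive answer must use something particular to hyperbolic length.

An averaged answer is known. Mirzakhani [Mir07] and Arana-Herrera [AH19] showed that the level sets of length functions, called *horospheres*, equidistribute weakly on moduli space. Besides ergodicity, the proof in [AH19] rests on two estimates. A mapping class group orbit is dominated by the lattice of all integral multicurves, and a thin level set is controlled by thickening it.

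The goal of this paper is to solve the window problem on a single surface.

*Main results.* Fix a connected oriented surface of genus $g$ with $n$ punctures, and assume throughout that
$$d:=6g-6+2n\ \ge\ 12 .$$
Let $\mathrm{Mod}$ be its mapping class group and $\mathcal{ML}$ its space of compactly supported measured laminations. Let $\mu$ be the Thurston measure. For a complete finite area hyperbolic structure $X$ and an integral simple multicurve $\gamma$, put
$$s(X,\gamma,L):=\#\{\alpha\in\mathrm{Mod}\cdot\gamma:\ \ell_X(\alpha)\le L\},\qquad B(X):=\mu(\ell_X\le1).$$
Mirzakhani's theorem says that $s(X,\gamma,L)\sim c_\gamma B(X)L^d$ with $c_\gamma>0$.

**Theorem 1.1.** *For every $X$, every $\gamma$ and every $h>0$,*
$$\lim_{L\to\infty}\frac{s(X,\gamma,L+h)-s(X,\gamma,L)}{L^{d-1}}=h\,d\,c_\gamma B(X).$$

Summing over the finitely many types gives the same statement for all simple closed geodesics. Summing over windows gives the following.

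**Corollary 1.2.** *For every $X$, $\gamma$ and $a>0$, the lengths $\ell_X(\alpha)$, $\alpha\in\mathrm{Mod}\cdot\gamma$, are equidistributed modulo $a$.*

Restrict the Weil–Petersson measure on Teichmüller space modulo $\mathrm{Stab}(\gamma)$ to the thickened horosphere $\{L<\ell(\gamma)\le L+h\}$, and push it to moduli space. Its density at $X$ is $s(X,\gamma,L+h)-s(X,\gamma,L)$. By [Mir08b], its mass is asymptotic to $hdc_\gamma b_{g,n}L^{d-1}$, where $b_{g,n}$ is the integral of $B$.

**Corollary 1.3.** *After normalization to mass one, these densities converge to $B(X)/b_{g,n}$ at every point $X$.*

**Remark 1.4.** The proof gives no rate. It does not cover $d<12$, so among closed surfaces genus two remains open.

*Sketch of the proof of Theorem 1.1.* Write $\ell=\ell_X$ and consider the $\mathrm{Mod}$-invariant signed measure
$$\mathfrak m:=\sum_{\alpha\in\mathrm{Mod}\cdot\gamma}\delta_\alpha-c_\gamma\,\mu .$$
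Let $\mathcal S_0$ be the space of real Schwartz functions on $\mathbf R$ with compactly supported Fourier transform.

A *weight* is a continuous, scale invariant function $R:\mathcal{ML}\setminus\{0\}\to[0,1]$. Put $\|R\|:=\int_{\ell\le1}R\,d\mu$. A family of weights $R_L$ is *slowly varying* if $|R_L(x)-R_L(x')|\to0$ uniformly over $\ell(x)\ge L/2$ and $\operatorname{dist}(x,x')\le1$. Here distance is measured in Dehn–Thurston coordinates. A constant family is slowly varying.

The first proposition bounds the orbit by the lattice of all integral multicurves, as in [AH19].

**Proposition 1.5.** *We have $|\mathfrak m|(t\le\ell\le t+1)\ll(1+t)^{d-1}$ for $t\ge0$. For $k\in\mathcal S_0$ and slowly varying $R_L$,*
$$\int R_L\,|k(\ell-L)|\,d|\mathfrak m|\ \ll_{X,k}\ (\|R_L\|+o(1))\,L^{d-1}.$$

**Proposition 1.6.** *Almost every lamination lies in an open cone $\mathcal C$ with the following property. For every weight $b$ supported in $\mathcal C$ and every $k\in\mathcal S_0$,*
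$$\int b\,k(\ell-L)\,d\mathfrak m=o(L^{d-1}).$$

To prove Proposition 1.6 we write most multicurves of length about $L$ as $\phi x$, with $\phi\in\mathrm{Mod}$ of size $K$ and $x$ a lattice point of size $L/K$. Each $\phi$ turns the window into a thin slab in the variable $x$. We show that these slabs sample correctly every Fourier uniform function on the lattice. The orbit is the sum of such a function and a locally periodic one. The slabs sample the periodic part correctly because the gradient of $\ell$ has irrational direction almost everywhere.

*Proof of Theorem 1.1.* Let $k\in\mathcal S_0$ and $\epsilon>0$. Choose weights $b_1,\dots,b_r$, each supported in a cone from Proposition 1.6, such that $R=1-\sum b_j\ge0$ and $\|R\|<\epsilon$. The two propositions give $\limsup L^{1-d}|\int k(\ell-L)\,d\mathfrak m|\ll\epsilon$, so this limit is zero.

Since $\mu(\ell\le t)=B(X)t^d$, the measures $\nu_L:=L^{1-d}\sum_{\alpha\in\mathrm{Mod}\cdot\gamma}\delta_{\ell(\alpha)-L}$ satisfy
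$$\int k\,d\nu_L\to dc_\gamma B(X)\int k .$$
By Proposition 1.5, $\nu_L([t,t+1])\ll(1+|t|)^{d-1}$ uniformly in $L\ge1$. As $\mathcal S_0$ is dense in Schwartz space, $\nu_L$ converges weakly to $dc_\gamma B(X)$ times Lebesgue measure. Evaluate on $(0,h]$. ∎

*Sources of the methods.* Convexity of length is due to Mirzakhani [Mir04]. Its flatness in typical directions was found for the punctured torus by McShane and Rivin [MR95], and our count of itineraries follows Birman and Series [BS85]. The factorization $\phi x$ is Vinogradov's bilinear method, used for semigroup orbits by Bourgain and Kontorovich [BK14]. Proposition 5.1 is modelled on the orthogonality criterion of Daboussi, Kátai and Bourgain–Sarnak–Ziegler [BSZ13]. Counting collinear pairs through close pairs is a device from incidence geometry; see [SV04, GSW19].

*Organization of the paper.* §2 lists the results we quote. In §3 we prove Proposition 1.5 and construct the factorization. In §4 we prove the sampling estimate for slabs. In §5 we prove Proposition 1.6.

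## 2. Background material

*Train tracks.* We use the following facts from [PH92]. The space $\mathcal{ML}$ is covered by the cones $V(\tau)$ of finitely many complete train tracks. The span of such a cone can be identified with $\mathbf R^d$ so that the integral multicurves are the points of $\mathbf Z^d$ and $\mu$ is Lebesgue measure. Changes of chart and mapping classes are piecewise integral linear, and they preserve Thurston's symplectic form. In the universal cover, train paths are uniform quasi-geodesics and are determined by their endpoints.

*Orbits.* Mirzakhani's theorem has the following stronger form.

**Theorem 2.1** ([Mir08b, Theorem 6.4]). *As $M\to\infty$, the measures $M^{-d}\sum_{\alpha\in\mathrm{Mod}\cdot\gamma}\delta_{\alpha/M}$ converge weakly to $c_\gamma\mu$.*

*Filling pairs.* Let $\mathcal Q$ be the set of pairs $(x,y)\in\mathcal{ML}^2$ with $i(x,z)+i(y,z)>0$ for all $z\ne0$. Let $\mathcal Q^1$ be the subset where $i(x,y)=1$, and put $g_t(x,y):=(e^tx,e^{-t}y)$. By [GM91], $\mathcal Q$ is the space of nonzero marked quadratic differentials and $g_t$ is the Teichmüller flow.

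**Theorem 2.2** ([GM91, Mas82, Vee86]; for charts, [PH92, §3.4] and [Mir08a]).

1. *$\mathcal Q$ is open and $\mathrm{Mod}$ acts on it properly discontinuously.*
2. *The measure $\mu\times\mu$ induces a finite measure on $\mathcal Q^1/\mathrm{Mod}$ that is invariant and ergodic for $g_t$.*
3. *Almost every $\lambda$ is generic, meaning that $i(\lambda,z)=0$ only when $z$ is a multiple of $\lambda$.*
4. *Near almost every pair $(\xi,\eta)$ there are train track charts in which $i$ is a nondegenerate bilinear pairing.*

*Conventions.* We write $e(t)=e^{2\pi it}$. The *size* of a cone in a chart is the measure of its intersection with the unit ball. For cones, $\mathcal U\Subset\mathcal V$ means $\overline{\mathcal U}\setminus\{0\}\subset\mathcal V$.

## 3. Linearization of hyperbolic length

*Regularity.* We first show that length is extremely close to linear near typical laminations, although it is linear on no open set.

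**Proposition 3.1.** *The function $\ell$ is convex and Lipschitz on $V(\tau)$. At almost every $x$ it is differentiable, $\nabla\ell(x)$ is not proportional to an integer vector, and*
$$\ell(x')-\nabla\ell(x)\cdot x'=O_{x,j}(|x'-x|^j)\quad\text{for every } j .$$

*Proof.* Let $x,x'\in V(\tau)$ be integral, and draw both along $\tau$. The two sides of a bigon follow the same train path, so bigons can be removed along $\tau$. Smoothing the remaining crossings gives $x+x'$. Minimal position is unique up to isotopy, so $x+x'$ is also a smoothing of the two geodesic representatives. Hence $\ell(x+x')\le\ell(x)+\ell(x')$, with strict inequality if $i(x,x')>0$.

Thus $\ell$ is convex. It is linear on no open cone, since by Theorem 2.2(3) every open cone contains intersecting integral points. Now fix $p\in\mathbf Z^d$. At most one multiple of $p$ occurs as a gradient of the positive, homogeneous, convex function $\ell$. The points where it occurs lie in a convex cone on which $\ell$ is linear, so they form a null set.

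Next consider an infinite oriented train path in the universal cover. Let $F$ be the decrease, along its first branch, of the Busemann function of its endpoint at infinity. The sum of $F$ over a period of a closed path is the length of the corresponding geodesic. Since train paths are uniform quasi-geodesics, $F=F_j+O(e^{-cj})$, where $F_j$ depends only on the first $j$ branches. Therefore
$$\ell(x)=\tfrac12\sum_{|w|=j}F_j(w)N_w(x)+O(e^{-cj}|x|),\tag{3.1}$$
where $N_w(x)$ is the mass of the strands of $x$ that follow the oriented path $w$.

These strands form an interval across the first branch. Its endpoints are a maximum and a minimum of integer linear forms in $x$ with coefficients $O(j)$. For a given $x$, only $O(j)$ of the $N_w(x)$ are nonzero, because the intervals are cut out by $O(j)$ preimages of cusps. So the difference between the sums in (3.1) for $j+1$ and $j$ has Lipschitz constant $O(j^2e^{-cj})$. It follows that $\ell$ is Lipschitz.

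Almost every unit vector $x$ satisfies $|m\cdot x|\gg_x|m|^{-d}$ for all nonzero $m\in\mathbf Z^d$. The sum in (3.1) is then linear on a ball about $x$ of radius $\asymp_x j^{-d-1}$. On this ball $\ell$ is within $O(e^{-cj})$ of a linear function. By convexity we may take that function to be $\nabla\ell(x)$, at the cost of a constant factor. Choosing $j\asymp|x'-x|^{-1/(d+1)}$ gives the last assertion. ∎

*Proof of Proposition 1.5.* We bound the orbit by the set of all integral multicurves and work in one cone $V(\tau)$. Fix a small ball $D$ in its interior, close to the origin. The translates $\alpha+D$ by integral $\alpha\in V(\tau)$ are disjoint and lie in $V(\tau)$. On $\alpha+D$ we have $\ell=\ell(\alpha)+O(1)$, which gives the first bound.

If $\ell(\alpha)\ge L/2$, we also have $R_L=R_L(\alpha)+o(1)$ on $\alpha+D$. The other $\alpha$ contribute $o(1)$. So the integral in question is
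$$\ll\int(R_L+o(1))(1+|\ell-L|)^{-d-1}\,d\mu+o(1),$$
and homogeneity gives the second bound. ∎

*Returns.* Fix a pair $(\xi,\eta)\in\mathcal Q^1$ of generic laminations as in Theorem 2.2(4). Choose small round open cones $\mathcal V\ni\xi$ and $\mathcal W\ni\eta$ with closures inside the charts, such that all nonzero pairs in $\overline{\mathcal V}\times\overline{\mathcal W}$ fill. We identify the second chart with the dual of the first, so that $i(x,y)=x\cdot y$. Fix smaller round cones $\mathcal V_1\Subset\mathcal V$ and $\mathcal W_1\Subset\mathcal W$ about $\xi$ and $\eta$.

**Lemma 3.2.** *Suppose that $p_j\to(\lambda,\lambda')$ in $\mathcal Q^1$ with $\lambda$ generic, that $t_j\to\infty$, and that $\phi_j^{-1}g_{t_j}p_j\to(\xi,\eta)$. Then, uniformly for $z$ in compact sets,*
$$e^{-t_j}\phi_jz\to i(z,\eta)\lambda,\qquad e^{-t_j}\phi_j^{-1}z\to i(z,\lambda)\eta .$$

*Proof.* Write $p_j=(\lambda_j,\lambda_j')$ and $\phi_j^{-1}g_{t_j}p_j=(\xi_j,\eta_j)$. If $z_j\to z$, then
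$$i(e^{-t_j}\phi_jz_j,\lambda_j)=e^{-2t_j}i(z_j,\xi_j)\to0,\qquad i(e^{-t_j}\phi_jz_j,\lambda'_j)=i(z_j,\eta_j)\to i(z,\eta).$$
Since $(\lambda,\lambda')$ fills, the sequence $e^{-t_j}\phi_jz_j$ is bounded. Since $\lambda$ is generic, its only limit point is $i(z,\eta)\lambda$. The second claim is symmetric. ∎

Let $O\subset\mathcal Q^1$ be a small neighborhood of $(\xi,\eta)$, defined by requiring $x\in\mathcal V_0$, $y\in\mathcal W_0$ and $|x|$ close to $|\xi|$. Here $\mathcal V_0\subset\mathcal V_1$ and $\mathcal W_0\subset\mathcal W_1$ are round cones. Call $\phi$ a *return* at time $t\ge t_0$ if $\phi^{-1}g_tp\in O$ for some $p\in O$.

By Lemma 3.2 we can fix $O$ and $t_0$ so that every return satisfies
$$\phi\mathcal V\subset\mathcal V_1,\quad\phi^{-1}\mathcal W\subset\mathcal W_1,\quad|\phi x|\asymp e^t|x|,\quad|\phi^{-1}y|\asymp e^t|y|\qquad(x\in\mathcal V,\ y\in\mathcal W).$$
The identity $\phi x\cdot y=x\cdot\phi^{-1}y$ shows that $\phi$ acts on $\mathcal V$ by a matrix $A_\phi$, and that $\phi^{-1}$ acts on $\mathcal W$ by $A_\phi^T$. This matrix lies in $GL_d(\mathbf Z)$ and preserves a fixed symplectic form. So, up to bounded factors, its singular values come in reciprocal pairs and lie in $[e^{-t},e^t]$.

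Call $X$ *adapted* if the gradients of $\ell_X$ on $\mathcal V_0$ lie in a compact subset of $\mathcal W$.

**Lemma 3.3.** *For almost every $\lambda$ there is $\psi\in\mathrm{Mod}$ such that $\lambda\in\psi\mathcal V_0$ and $\psi^{-1}X$ is adapted.*

*Proof.* By ergodicity, almost every $\lambda$ is generic and belongs to a pair $p=(\lambda,\lambda')$ with $\psi_j^{-1}g_{t_j}p\to(\xi,\eta)$ for some $t_j\to\infty$. By Lemma 3.2, the convex functions $x\mapsto e^{-t_j}\ell_X(\psi_jx)$ converge locally uniformly on $\mathcal V$ to $\ell_X(\lambda)\,x\cdot\eta$. Hence their gradients converge uniformly on $\mathcal V_0$. Take $\psi=\psi_j$ with $j$ large. ∎

*The factorization.* In the next two statements, implied constants may depend on $\epsilon$ but not on $K$.

**Proposition 3.4.** *Let $\epsilon>0$, and let $\mathcal G\subset\mathcal V_0$ be a cone whose complement in $\mathcal V_0$ has size less than $\epsilon$. There is $\kappa>0$ such that, for all large $K$, there are a set $\Phi$ of returns at times $\log K+O(1)$ and weights $\chi_\phi$, $\phi\in\Phi$, with the following properties.*

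1. *Each point lies in $O(1)$ of the cones $\phi\mathcal V$, and $\#\Phi\ll K^d$.*
2. *Each cone $\phi\mathcal V$ meets $\mathcal G$ and has angular diameter at most $K^{-\kappa}$.*
3. *The weights $\chi_\phi\circ\phi$ are supported in $\mathcal V_0$ and belong to a finite family independent of $K$.*
4. *$R:=1-\sum\chi_\phi$ is a weight, it vanishes on $\mathcal V_0$ outside a cone of size $2\epsilon$, and $|\nabla R(x)|\ll K^2/|x|$.*

*Proof.* Fix a round cone $\mathcal U\Subset\mathcal V_0$ about $\xi$, and let $O'\subset O$ be the part where $x\in\mathcal U$. By ergodicity and invariance of the measure, there is $T$ independent of $K$ such that all but a small fraction of $p\in O$ have $\phi^{-1}g_tp\in O'$ for some $\phi$ and some $t\in[\log K,\log K+T]$. The first coordinate of $p$ then lies in $\phi\mathcal U$.

By the ergodic theorem, outside another small fraction of $O$ the orbit visits $\mathrm{Mod}\cdot O$ at $\gg\log K$ earlier times, with all gaps at least $t_0$. Then $\phi$ is a product of $\gg\log K$ returns. Each return maps $\mathcal V$ linearly into $\mathcal V_1$, so it contracts the Hilbert metric of $\mathcal V$ by a definite factor. This gives the diameter bound.

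Let $\Phi$ consist of those $\phi$ obtained in this way for which $\phi\mathcal U$ meets $\mathcal G$. By Fubini's theorem we can arrange that the cones $\phi\mathcal U$ cover $\mathcal V_0$ outside a cone of size $2\epsilon$.

Suppose that $\phi x=\phi'x'$ with $x,x'\in\mathcal V$ and $|x|=1$. Then $\phi^{-1}\phi'$ maps $(x',\phi'^{-1}\eta/K)$ to $(x,\phi^{-1}\eta/K)$. Both pairs lie in a fixed compact subset of $\mathcal Q$, so $\phi^{-1}\phi'$ belongs to a fixed finite set. Each $\phi\mathcal V$ has size $\asymp K^{-d}$, so (1) follows.

Finally, take a smooth weight $\chi$ supported in $\mathcal V_0$ and equal to $1$ on $\mathcal U$. Order $\Phi$ and put
$$\chi_\phi:=(\chi\circ\phi^{-1})\prod_{\phi'<\phi}(1-\chi\circ\phi'^{-1}).$$
The finiteness just proved gives (3). Moreover $R=\prod_\phi(1-\chi\circ\phi^{-1})$, with boundedly many nontrivial factors at each point. Together with $\|A_\phi^{-1}\|\ll K$, this gives (4). ∎

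**Lemma 3.5.** *Let $y_\phi=A_\phi^Tz_\phi$ for $\phi\in\Phi$, where the $z_\phi$ lie in a fixed compact subset of $\mathcal W$. For $K^{-2}\le\rho\le1$, at most $O(K^d\rho^{d/2})$ of the $y_\phi$ lie within angle $\rho$ of any given direction.*

*Proof.* Let $D$ be a small fixed ball about $0$, and put $E_\phi:=A_\phi^TD$. The ellipsoids $y_\phi+E_\phi$ have bounded overlap. Indeed, if $\phi^{-1}z=\phi'^{-1}z'$ with $z\in z_\phi+D$ and $z'\in z_{\phi'}+D$, then $\phi\phi'^{-1}$ maps $(\phi'\xi/K,z')$ to $(\phi\xi/K,z)$. Hence it lies in a fixed finite set.

For $1\le s\ll K$ we have $\min(s,\rho K)\min(s^{-1},\rho K)\gg\rho$. So the part $E'_\phi$ of $E_\phi$ within distance $\rho K$ of $0$ has volume $\gg\rho^{d/2}$. The ellipsoid $E_\phi$ also contains a segment of length $\asymp K$ in the direction of $y_\phi$. By convexity it contains $\gg\rho^{-1}$ disjoint translates of $\frac12E'_\phi$ along that segment.

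If $y_\phi$ is within angle $\rho$ of the given direction, these translates, shifted by $y_\phi$, lie in one fixed cylinder of length $O(K)$ and radius $O(\rho K)$. The number of such $\phi$ is therefore $\ll K^d\rho^{d-1}/\rho^{d/2-1}$. ∎

## 4. Equidistribution of thin slabs

*Setting.* From now on
$$L=K^{5.9},\qquad M:=L/K=K^{4.9},\qquad N:=K^d .$$
Since $d\ge12$, we have $L^2/N\to0$. Fix $k\in\mathcal S_0$ with $\hat k$ supported in $[-\Theta,\Theta]$, where $\Theta\ge1$. Let $Y$ be a finite family of vectors in $\mathcal W$ such that:

- (Y1) $|y|\asymp K$ for all $y\in Y$.
- (Y2) For $K^{-2}\le\rho\le1$, at most $O(N\rho^{d/2})$ members lie within angle $\rho$ of any direction.
- (Y3) No nonzero integer vector lies within $1/M$ of a segment $[-2\Theta,2\Theta]\,y$.

Implied constants may depend on $k$, on the constants in these conditions, and on $C_0$ below. This section proves the following estimate.

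**Proposition 4.1.** *Given $C_0$ and $\epsilon_1>0$, there is $\epsilon_2>0$ such that the following holds for large $L$. Let $G:\mathbf Z^d\to[-C_0,C_0]$ be supported in $|x|\le C_0M$, with $\sup|\widehat G|\le\epsilon_2M^d$. Then*
$$\sum_{y\in Y}\Big|\sum_xG(x)\,k(x\cdot y-L)\Big|\le\epsilon_1L^{d-1}.$$

By (Y2) we may split $Y$ into boundedly many parts and assume that the unit vectors $y/|y|$ form a $K^{-2}$-separated set $U$.

*Resonances.* For distinct $u,v\in U$, let $\Pi(u,v)$ be their span and put $a(u,v):=|u\wedge v|$. A *resonance* of the pair is a nonzero $m\in\mathbf Z^d$ within $1/M$ of $\Pi(u,v)$. Let $\sigma(u,v)$ be the minimum of $1$ and of $|m|/K$ over all resonances.

**Lemma 4.2.** *For $0<t\le1$, the number of pairs with $\sigma\le t$ is $O(N^2t^7)$.*

*Proof.* We may assume $1/K\le t<1$. Call the $O(K^{-2})$-neighborhood of a plane through $0$ a *tube*. We use three facts.

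(i) A ball of radius $\rho\ge K^{-2}$ contains $O(N\rho^6)$ points of $U$. Hence, for every $\rho$, only $O(N^2\rho^6)$ pairs have $0<a\le\rho$.

(ii) A tube contains $O(K^2)$ points of $U$. If $T\subset U$ lies in a tube and $K^{-2}\le\rho\le1$, then covering $T$ by $O(1/\rho)$ small sets and applying Cauchy–Schwarz gives
$$|T|^2\ll\rho^{-1}\big(|T|+\#\{(u,v)\in T^2:\ 0<a(u,v)\le\rho\}\big).\tag{4.1}$$

(iii) Only $O(K^2)$ integer vectors of norm at most $K$ lie within distance $O(1)$ of a given plane.

*Step 1: pairs near a rational plane.* Let $\mathcal L(u,v)$ be the set of integer vectors of norm at most $tK$ within $K^{-3.5}$ of $\Pi(u,v)$. The wedge of any three of them has norm $O(K^{-1.5})$ and so vanishes. Thus $\mathcal L$ has rank at most two. We claim that
$$\sum_{\operatorname{rank}\mathcal L(u,v)=2}\#\mathcal L(u,v)\ll N^2t^{10}.\tag{4.2}$$

Suppose that $\mathcal L$ spans a plane $P$ whose integer lattice has covolume $\asymp\Delta=sK^2$, with $s$ dyadic. Then $s\ll t^2$ and $\#\mathcal L\ll t^2/s$. Comparing the wedge of two independent vectors of $\mathcal L$ with its projection to $\Pi(u,v)$ shows that $u$ and $v$ lie within $O(K^{-2.5}/\Delta)$ of $P$. Let $T_P$ be the set of all points of $U$ that are this close to $P$.

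Summing over $s$ will give (4.2) once we know that $\sum_P|T_P|^2\ll N^2s^5$. Here $P$ runs over the planes that occur for the given $s$. There are $O(\Delta^d)=O(N^2s^d)$ rational planes of covolume $O(\Delta)$ [Sch68]. If $s\le K^{-4/7}$, the bound $|T_P|\ll K^2$ suffices, so assume $s\ge K^{-4/7}$.

If $u,v\in T_P$ are distinct, then $P$ makes an angle $O(K^{-2.5}/(\Delta a))$ with $\Pi(u,v)$. Suppose $a\ge K^{-1.4}$. A second such plane would contain an integer vector $m\notin P$ of norm at most $K$, and then
$$1\ll\Delta\operatorname{dist}(m,P)\ll K^{-1.5}/a\le K^{-0.1}.$$
So $P$ is unique. For smaller $a$ we still have $a\gg K^{-2}$, so the vectors spanning $P$ lie within $O(K^{1/2}/\Delta)=O(1)$ of $\Pi(u,v)$. By (iii) there are $O(K^4)$ choices of $P$.

Now (4.1) with $\rho=s$ gives
$$\sum|T_P|^2\ll s^{-1}\Big(\sum|T_P|+N^2s^6+N^2K^{-8.4}K^4\Big).$$
We have $K^{-4.4}\le s^6$ and $\sum|T_P|\ll(N^2s^d\sum|T_P|^2)^{1/2}$. Hence $\sum|T_P|^2\ll N^2(s^{d-2}+s^5)$, which proves (4.2).

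*Step 2: all pairs.* We count triples $(m,u,v)$ in which $m$ is a primitive resonance of $(u,v)$ with $|m|\le tK$. There are $O(Nt^d)$ choices of $m$. Put $\hat m=m/|m|$ and $r(u)=|u\wedge\hat m|$, and order the pair so that $r(u)\le r(v)$. Then
$$|u\wedge v\wedge\hat m|\le\frac{a(u,v)}{M|m|}\ll\frac{r(v)}{M|m|}.\tag{4.3}$$

There are $O(N^2t^d)$ triples with $r(u)\le K^{-2}$. If $r(u)\ge K^{-2}$, then (4.3) puts $v$ in a tube about the span of $m$ and $u$. So the triples with $K^{-2}\le r(u)\le r_0$ number $O(N^2t^dr_0^6K^2)$. Taking $r_0=1$ proves the lemma when $t\le K^{-0.4}$. For $t\ge K^{-0.4}$, taking $r_0=K^{-1/3}$ leaves only the triples with $r(u)\ge K^{-1/3}$.

For these triples, (4.3) shows that the projections of $u$ and $v$ to $m^\perp$ span lines at an angle $O(w)$, where $w:=K^{1/3}/(M|m|)$. Cover the projective space of $m^\perp$ by balls of radius $O(w)$, with bounded overlap, so that any two such lines lie in a common ball. For each $m$ and each ball, let $T$ be the set of points with $r\ge K^{-1/3}$ that project into the ball. Each $T$ lies in a tube, $\sum|T|\ll N^2t^d$, and the remaining triples number at most $\sum|T|^2$.

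Distinct $u,v\in T$ satisfy $\operatorname{dist}(m,\Pi(u,v))\ll K^{1/3}/(Ma)$. If $a\ge K^{-1}$, this forces $m\in\mathcal L(u,v)$, and a set $\mathcal L$ of rank one contains at most two primitive vectors. If $a<K^{-1}$, then (iii) leaves $O(K^2)$ choices of $m$. Using (4.1) with $\rho=t^2$, together with (i) and (4.2), we get
$$\sum|T|^2\ll N^2t^{-2}\big(t^d+t^{12}+t^{10}+K^{-6}K^2\big)\ll N^2t^8 .\qquad∎$$

*Correlations of two slabs.* Let $H$ be a large constant, and let $J$ be a small constant multiple of $L$. Put
$$I_1:=\{1/(2J)\le|\theta|\le1/H\},\qquad I_2:=[-\Theta,\Theta].$$
Let $\mathcal A_j(y,y')$ be the area of the set of $(\theta,\theta')\in I_j^2$ with $\operatorname{dist}(\theta y-\theta'y',\mathbf Z^d)\le1/(2M)$.

**Lemma 4.3.** *With implied constants independent of $H$ and $J$,*
$$\sum_{y,y'}\mathcal A_2\ll\frac{N^2}{L^2},\qquad\sum_{y,y'}\mathcal A_1\mathcal A_2\ll\frac{N^2}{L^4}\Big(H^{-19/8}+(J/L)^{1/4}+\frac{L^2}N\Big).$$

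*Proof.* If $y=y'$, both areas are $O(1/L)$ by (Y3). These terms are acceptable.

Let $y\ne y'$. Each integer vector contributes area $O(L^{-2}a^{-1})$. The difference of two contributing vectors is a resonance, so these vectors are $\sigma K$-separated. They lie within $1/M$ of a planar disc, of radius $O(K)$ for $\mathcal A_2$ and $O(K/H)$ for $\mathcal A_1$. The zero vector contributes to $\mathcal A_1$ only if $a\ll J/L$. Hence
$$\mathcal A_2\ll\frac1{L^2a\sigma^2},\qquad\mathcal A_1\ll\frac1{L^2a}\Big(\mathbf 1_{a\ll J/L}+\frac{\mathbf 1_{\sigma\ll1/H}}{H^2\sigma^2}\Big).$$
By (i) and Lemma 4.2, the number of pairs with $a\asymp a_0$ and $\sigma\asymp\sigma_0$ is
$$\ll N^2\min(a_0^6,\sigma_0^7)\le N^2a_0^{9/4}\sigma_0^{35/8}.$$
Sum over dyadic $a_0,\sigma_0\le1$. ∎

We can now prove the main estimate of this section.

*Proof of Proposition 4.1.* Fix a Schwartz function $\varpi\ge0$ on $\mathbf R^d$ with $\varpi\ge1$ on $|x|\le2C_0$ and with $\widehat\varpi$ supported in the ball of radius $1/2$. Let $p$ be a real Schwartz function with $\hat p=O(1)$ supported in $I_j$. Poisson summation gives, uniformly in $t$,
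$$\Big|\sum_x\varpi(x/M)\,p(x\cdot y-t)\,p(x\cdot y'-t)\Big|\ll M^d\mathcal A_j(y,y').\tag{4.4}$$

Put $G_y(t):=\sum_xG(x)k(x\cdot y-t)$. Choose $\omega\in\mathcal S_0$ with $\omega(0)=1$ and $\hat\omega$ supported in $[-1/2,1/2]$. The function $G_y(t)\,\omega((t-L)/H)$ has Fourier transform supported in $[-\Theta-1,\Theta+1]$, so
$$G_y(L)^2\ll\int\omega\big((t-L)/H\big)^2G_y(t)^2\,dt .$$
Using a smooth even frequency cutoff at scale $1/J$, write $\omega(t/H)^2=H(p_0(t)+p_1(t))$. Here $|p_0|\ll1/J$, and $\hat p_1=O(1)$ is supported in $I_1$.

For the term $p_0$, let $k_2$ be the autocorrelation of $k$ and put $C(w):=\sum_xG(x)G(x+w)$. By Parseval, $\|C\|_2\le\sup|\widehat G|\,\|G\|_2\ll\epsilon_2M^{3d/2}$. Cauchy–Schwarz in $w$, (4.4) and Lemma 4.3 give
$$\sum_y\int G_y^2=\sum_wC(w)\sum_yk_2(w\cdot y)\ll\epsilon_2M^{2d}N/L .$$

For the term $p_1$, substitute $t=x\cdot y-s$ to get
$$\sum_y\int p_1(t-L)G_y(t)^2dt=\int k(s)\sum_{x,w}G(x)G(x+w)\sum_yp_1(x\cdot y-s-L)\,k(w\cdot y+s)\,ds .$$
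For each $s$, apply Cauchy–Schwarz over all lattice points $(x,w)$, with the majorant $\varpi(x/M)\varpi(w/M)$. After the square is expanded, the sums over $x$ and over $w$ separate. By (4.4), the whole expression is $\ll M^{2d}(\sum\mathcal A_1\mathcal A_2)^{1/2}$.

Combining the two terms and using Lemma 4.3, we obtain
$$\sum_yG_y(L)^2\ll\frac{NM^{2d}}{L^2}\Big(H^{-3/16}+H(J/L)^{1/8}+\epsilon_2HL/J+o(1)\Big).$$
Choose $H$ large, then $J/L$ small, then $\epsilon_2$ small. Since $\#Y\ll N$ and $NM^d=L^d$, a last application of Cauchy–Schwarz completes the proof. ∎

## 5. Equidistribution of thin shells

*Fourier uniformity of orbits.* Let $f$ be the indicator function of $\mathrm{Mod}\cdot\gamma$ on $\mathcal V\cap\mathbf Z^d$. Its large Fourier coefficients lie near rational points of bounded denominator. In the next statement and its proof, $M$ and $K$ are independent parameters.

**Proposition 5.1.** *Given $\Psi\in C_c(\mathcal V_0)$ and $\epsilon_3>0$, there are $Q$ and $C$ such that, for large $M$,*
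$$\Big|\sum_xf(x)\Psi(x/M)e(\zeta\cdot x)\Big|\le\epsilon_3M^d\quad\text{whenever}\quad\operatorname{dist}(\zeta,Q^{-1}\mathbf Z^d)>C/M .$$

*Proof.* If not, the bound fails along a sequence $(M,\zeta)$ with $M\to\infty$ and $M\operatorname{dist}(\zeta,q^{-1}\mathbf Z^d)\to\infty$ for every $q$. Pass to a subsequence so that, for each $m\in\mathbf Z^d$, the quantity $M\operatorname{dist}(m\cdot\zeta,\mathbf Z)$ is either bounded or tends to infinity. The vectors $m$ for which it is bounded form a subgroup $\mathcal M$ of infinite index, so they lie in a hyperplane.

Apply Proposition 3.4 with $\mathcal G=\mathcal V_0$, a small $\epsilon$ and a large fixed $K$. The remainder $R$ contributes $O_\Psi(\epsilon M^d)$ to the sum. Since $f(A_\phi x)=f(x)$, the rest equals
$$\sum_{|x|\ll M/K}f(x)\sum_{\phi\in\Phi}\chi_\phi(A_\phi x)\,\Psi(A_\phi x/M)\,e(A_\phi^T\zeta\cdot x).$$
Apply Cauchy–Schwarz in $x$, dominating $f$ by $1$, and expand the square.

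Fix $x_0\in\mathcal V\cap\mathbf Z^d$. If $(A_\phi-A_{\phi'})x_0\notin\mathcal M$, then $M\operatorname{dist}((A_\phi-A_{\phi'})^T\zeta,\mathbf Z^d)\to\infty$. The sum over $x$ for that pair is then $o(M^d)$.

For a given $\phi$, only $O(K^{d-1})$ elements $\phi'$ remain. Indeed, the points $A_{\phi'}x_0$ have norm $O(K)$, lie in one affine hyperplane, and are repeated $O(1)$ times. Each remaining pair contributes $O((M/K)^d)$.

So the original sum is at most $(O_\Psi(\epsilon)+O_{\Psi,\epsilon}(K^{-1/2})+o(1))M^d$. This is a contradiction for small $\epsilon$ and large $K$. ∎

*Conclusion of the argument.* We return to the parameters $K,L,M$ of §4.

*Proof of Proposition 1.6.* By Lemma 3.3 and the invariance of $\mathfrak m$, we may assume that $X$ is adapted and that $b$ is supported in $\mathcal V_0$.

Fix $\epsilon>0$. By Proposition 3.1 and the theorems of Lusin and Egorov, there is a cone $\mathcal G\subset\mathcal V_0$ with these properties. Its set of directions is compact, and its complement in $\mathcal V_0$ has size less than $\epsilon$. On its unit vectors, $\nabla\ell$ is continuous, it is never proportional to an integer vector, and each flatness estimate holds uniformly.

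Apply Proposition 3.4. For $\phi\in\Phi$, choose a unit vector $x_\phi\in\phi\mathcal V\cap\mathcal G$ and put $y_\phi:=A_\phi^T\nabla\ell(x_\phi)$. Flatness and the diameter bound give, for every $j$,
$$\ell(A_\phi x)=x\cdot y_\phi+O_j(L^{-j}|x|)\qquad(x\in\mathcal V).\tag{5.1}$$
By compactness, the set $[-2\Theta,2\Theta]\,\nabla\ell(\mathcal G)$ stays a positive distance from $Q^{-1}\mathbf Z^d\setminus\{0\}$, for every $Q$. Since $A_\phi\in GL_d(\mathbf Z)$ and $\|A_\phi^{-1}\|\ll K$, it follows that
$$\operatorname{dist}\big(\theta y_\phi,\ Q^{-1}\mathbf Z^d\setminus\{0\}\big)\gg_Q1/K\qquad(|\theta|\le2\Theta).\tag{5.2}$$
By this and Lemma 3.5, the family $(y_\phi)$ satisfies (Y1)–(Y3).

Write $b=bR+\sum b\chi_\phi$. Since $K^2/L\to0$, the weights $bR$ are slowly varying. By Proposition 1.5 they contribute $O(\epsilon L^{d-1})+o(L^{d-1})$, with a constant independent of $\epsilon$. The same proposition lets us replace $b$ by $b(x_\phi)$ on $\phi\mathcal V$, with total error $o(L^{d-1})$.

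In the term indexed by $\phi$, change variables by $\phi$. Because $k$ decays rapidly, we may insert a fixed radial cutoff restricting to $|x|\asymp M$, and then apply (5.1). By Proposition 3.4(3), only finitely many functions $\Psi\in C_c(\mathcal V_0)$ arise, all with values in $[0,1]$. It remains to show, for each of them, that
$$\sum_{\phi\in\Phi}\Big|\int\Psi(x/M)\,k(x\cdot y_\phi-L)\,d\mathfrak m(x)\Big|=o(L^{d-1}).\tag{5.3}$$

Let $\epsilon_1>0$. Take $\epsilon_2$ from Proposition 4.1, and then $Q$ and $C$ from Proposition 5.1 with $\epsilon_3=\epsilon_2/4$. Let $\beta$ be a smooth probability density supported in the unit ball. For small $r>0$, put $\beta_r(x):=r^{-d}\beta(x/r)$ and define on $\mathbf Z^d$
$$F(x):=f(x)\Psi(x/M),\qquad\nu(x):=(Q/M)^d\beta_r(x/M)\,\mathbf 1_{Q\mathbf Z^d}(x),\qquad G:=F-F*\nu .$$
For large $M$ we have $|\hat\nu|\le2$. Within $C/M$ of $Q^{-1}\mathbf Z^d$ we have $\hat\nu=1+O(rC)+o(1)$. So $\sup|\widehat G|\le\epsilon_2M^d$ once $r$ is small. Also $|G|\le3$, and $G$ is supported in a ball of radius $O(M)$, independently of $Q$ and $r$. By Proposition 4.1, $G$ contributes at most $\epsilon_1L^{d-1}$ to (5.3).

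For the part $F*\nu$, fix $y=y_\phi$ and apply Poisson summation on $Q\mathbf Z^d$. By (5.2), and since $M/K$ is a positive power of $L$, the nonzero frequencies contribute $O(L^{-j})$ for every $j$. Thus
$$\sum_x\nu(x-z)\,k(x\cdot y-L)=L^{-1}B_y(z/M)+O(L^{-j}),$$
where
$$B_y(z):=L\int\beta_r(x-z)\,k(Mx\cdot y-L)\,dx .$$
For fixed $r$, the functions $B_y$ are uniformly bounded and uniformly Lipschitz. Theorem 2.1 therefore applies uniformly to the test functions $\Psi B_y$, and gives
$$\sum_x(F*\nu)(x)\,k(x\cdot y-L)=c_\gamma\int(\Psi*\beta_r)(x/M)\,k(x\cdot y-L)\,dx+o(M^d/L).$$
Replacing $\Psi*\beta_r$ by $\Psi$ costs $O(\epsilon_1M^d/L)$ if $r$ is small enough. The resulting integral cancels the contribution of $-c_\gamma\mu$ to (5.3).

There are $O(K^d)$ elements $\phi$, so the left side of (5.3) is $O(\epsilon_1L^{d-1})$ for large $L$. Let $\epsilon_1\to0$, and then $\epsilon\to0$. ∎
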